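\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CW}{\mathcal W}
\newcommand{\Fj}{\mathfrak j}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak f_{\mathfrak s}}
\newcommand{\fa}{\mathfrak f_{\mathfrak a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[Conductors and Character Expansions]{Artin Conductors and Local Character Expansions}
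\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field. We compute all the coefficients in the Harish-Chandra--Howe local character expansion of any irreducible representation of $\GL_n(F)$ from its $L$-parameter, with no restriction on $p$ or on the ramification. For a tempered representation the answer is a finite recursion whose only input is Artin conductors of tensor products (Theorem \ref{thm:CF}). The same formula expresses the character, at every regular compact element with an eigenvalue in $F$, through characters of smaller groups. Both results come from an arithmetic branching law (Theorem \ref{thm:SA}): the first non-zero descent of the difference of two tempered characters is a sum of discrete series characters, with multiplicities given by differences of conductors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

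Fix a finite extension $F$ of $\BQ_p$ with residue field of order $q$, and write $G_n=\GL_n(F)$. By theorems of Howe \cite{Ho74} and Harish-Chandra \cite{HC99}, the character of a smooth representation $\pi$ of $G_n$ of finite length has an expansion
\begin{equation}\label{LCE}
\Theta_\pi(\exp X)=\sum_{\lambda\vdash n}c_\lambda(\pi)\,\widehat\mu_\lambda(X)
\end{equation}
for $X$ near $0$. Here $\widehat\mu_\lambda$ is the Fourier transform of the invariant measure on the nilpotent orbit of Jordan type $\lambda$, normalized as in Section \ref{ssec-germs}. There is such an expansion for every reductive group, and the maximal orbits in it form the {\sl wavefront set}.

For classical groups, Jiang, Liu and Zhang \cite{JLZ22} proposed to read the wavefront set from the enhanced $L$-parameter, through consecutive descents governed by the root numbers of the Gan--Gross--Prasad conjecture. Chen, Jiang, Liu and Zhang \cite[Theorems 1.4 and 1.5]{CJLZ} proved the first step for generic parameters. They showed that the spectral and arithmetic first occurrence indices agree, and that the spectrum of the first descent consists of the predicted discrete series. See \cite{JLLMZ} for the resulting description of wavefront sets over $\mathbb R$, and \cite{AC26} for upper bounds over $p$-adic fields. These works concern the maximal orbits. Behind them lies a larger question.

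\begin{ques}[Arithmetic of the Character Expansion]\label{ques}
Can all the coefficients of the local character expansion be computed from the $L$-parameter, and from which of its invariants?
\end{ques}

The Gan--Gross--Prasad multiplicities cannot suffice. For a representation $\tau\rtimes\pi_0$ of a classical group, they do not depend on the tempered representation $\tau$ of the general linear factor (\cite[Proposition 5.1]{CJLZ}), whereas the expansion does. So the question must first be settled for $G_n$, the unitary group of the split quadratic algebra. This is what we do here.

For $G_n$, the leading term of \eqref{LCE} was found by M\oe glin and Waldspurger \cite{MW87}, and for a discrete series the last coefficient is a multiple of the formal degree. The Iwahori-spherical case is treated in \cite{Gu23}. For tame supercuspidal representations, Murnaghan \cite{Mu96} identified the coefficients with Shalika germs, which were computed for tame elements by Waldspurger \cite{W89} and by Kivinen and Tsai \cite{KT22}. We refer to \cite{HV24} for general properties and further cases. To our knowledge, no formula for the intermediate coefficients was available for general wildly ramified representations.

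Our method is a descent of characters. Let $\Omega_k$ be the set of regular semisimple $t\in G_k$ that lie in a compact subgroup and satisfy $\Delta(t):=|\det(1-t)|\neq0$. For $n=k+\ell$ and $t\in\Omega_k$, let $c_{[\ell]}(\pi,t)$ be the coefficient of the regular nilpotent orbit of $\mathfrak{gl}_\ell$ in the expansion of $\Theta_\pi$ at $t\oplus1_\ell$. Such coefficients appear in Waldspurger's multiplicity formula \cite{W10}. We define the {\sl descent of $\Theta_\pi$ to $G_k$} by
\begin{equation}\label{descent}
\CD_k(\pi)(t):=\Delta(t)^{\ell-1}c_{[\ell]}(\pi,t),\qquad t\in\Omega_k,
\end{equation}
and put $\CD_k(\pi)=0$ for $k>n$. It plays the role of the twisted Jacquet module attached to the partition $[\ell,1^k]$. In particular,
\[
\CD_{n-1}(\pi)(t)=\Theta_\pi(t\oplus1),\qquad \CD_n(\pi)=\Delta^{-1}\Theta_\pi .
\]

On the arithmetic side, let $\DS_k$ be the set of unitary discrete series of $G_k$ up to unramified twist. For $\delta\in\DS_k$ we call $d_\delta=k$ its {\sl rank}, and denote by $f_\delta$ the number of unramified characters that fix $\delta$. If $\varphi_\pi$ is the $L$-parameter of $\pi$, put
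\[
a(\pi,\delta):=\text{the Artin conductor of }\varphi_\pi\otimes\varphi_\delta^\vee .
\]
For irreducible tempered representations $\pi,\pi'$ of $G_n$, define
\begin{equation}\label{mdelta}
m_\delta=m_\delta(\pi,\pi'):=\frac{a(\pi',\delta)-a(\pi,\delta)}{f_\delta}.
\end{equation}
These are integers, and only finitely many are non-zero in each rank (Section \ref{sec-AD}).

The {\sl spectral first occurrence index} $\fs(\pi,\pi')$ is the least $k$ with $\CD_k(\pi)\neq\CD_k(\pi')$. The {\sl arithmetic first occurrence index} $\fa(\pi,\pi')$ is the least $k$ with $m_\delta\ne0$ for some $\delta\in\DS_k$. Both may be infinite. Note that we index by the rank $k$, while \cite{CJLZ} uses the corank.

\begin{thm}[Arithmetic Branching Law]\label{thm:SA}
For irreducible tempered representations $\pi,\pi'$ of $G_n$, one has $\fs(\pi,\pi')=\fa(\pi,\pi')$. If this common value $k$ is finite, then
\begin{equation}\label{law}
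\CD_k(\pi)-\CD_k(\pi')=\sum_{\delta\in\DS_k}m_\delta\,\Theta_\delta\qquad\text{on }\Omega_k .
\end{equation}
\end{thm}

For $n=2$ and $k=1$, this is a counterpart on the split torus of Tunnell's formula \cite{Tu83}, with conductors in place of root numbers.

The total descent $\CD(\pi)=\sum_k\CD_k(\pi)$ lies in a graded ring whose product is parabolic induction of class functions (Section \ref{ssec-DPI}). We encode \eqref{LCE} in a similar way. Let $\lambda'$ be the transpose of $\lambda$, let $y_j$ be a variable of degree $j$ for $j\ge1$, and let $y_0=1$. Put
\[
C(\pi):=\sum_{\lambda\vdash n}c_\lambda(\pi)\prod_{i=1}^{\lambda_1} y_{\lambda'_i-1}.
\]
For fixed $n$, distinct partitions $\lambda$ give distinct monomials, of degree $n-\lambda_1<n$. If $\pi$ is irreducible and tempered, then $\CD(\pi)$ and $C(\pi)$ have constant term $1$, so their rational powers are defined. Let $\St_n$ be the Steinberg representation. The {\sl slope} of $\pi$ is the largest upper ramification break of $\varphi_\pi$.

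\begin{thm}[Character Formula]\label{thm:CF}
Let $\pi$ be an irreducible tempered representation of $G_n$, $n\geq2$, of slope at most $e$. Let $S$ be the finite set of classes of discrete series of rank less than $n$ and slope at most $e$. There is a unique function $\omega\colon S\cup\{\St_n\}\to\BQ$ such that
\begin{equation}\label{system}
\sum_\delta\omega(\delta)\,d_\delta=n,\qquad
\sum_\delta\omega(\delta)\,a(\delta,\delta')=a(\pi,\delta')\quad(\delta'\in S).
\end{equation}
In all degrees less than $n$, one has
\begin{equation}\label{product}
C(\pi)=\prod_{\delta}C(\delta)^{\omega(\delta)}\qquad\text{and}\qquad
\CD(\pi)=\prod_{\delta}\CD(\delta)^{\omega(\delta)} .
\end{equation}
\end{thm}

The factors for $\St_n$ are explicit, by \eqref{Steinberg}, and the other factors come from smaller groups. The first identity is therefore a closed recursion for the whole expansion. The second one, in degree $n-1$, computes $\Theta_\pi(t\oplus1)$. Recall that an irreducible representation is an integral combination of standard modules, with coefficients that are read from its $L$-parameter through Kazhdan--Lusztig polynomials (\cite{Z80,BK93,CG97}). We obtain the answer to Question \ref{ques} for $G_n$.

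\begin{cor}[All Irreducible Representations]\label{cor:all}
For every irreducible representation $\pi$ of $G_n$, all the coefficients $c_\lambda(\pi)$ are computed by finitely many rational operations from Artin conductors and these Kazhdan--Lusztig coefficients. Together with the determinants of the parameters involved, the same data compute $\Theta_\pi$ at every regular diagonal matrix with unit entries.
\end{cor}

For the other classical groups, this supplies the contribution of all general linear factors of Levi subgroups. We do not treat their elliptic tempered characters. Nor do we obtain a formula for $\Theta_\pi$, away from the center, at elements with no eigenvalue in $F$.

The proof uses no construction of supercuspidal representations. In the Kirillov model, the projector onto the vectors fixed by a suitable compact open subgroup is a product of two cutoffs, one of them conjugated by the Rankin--Selberg gamma factor. This use of the functional equation comes from the theory of newforms \cite{JPSS81}. We show that the trace of such a product is asymptotically unchanged when the gamma factor is deformed through multiplicative unitary functions on the tempered dual. The invariants of these deformations are winding numbers, and the winding numbers are the conductors. In rank one this is the index of a pair of projections \cite{ASS94}; compare also Connes's local trace formula \cite{Co99}.

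Section \ref{sec-DC} develops the descent of characters and states the main technical result, Proposition \ref{prop:key}. Section \ref{sec-AD} collects the facts on conductors. In Section \ref{sec-SAFD} we deduce Theorems \ref{thm:SA} and \ref{thm:CF} and Corollary \ref{cor:all}, and give examples. Proposition \ref{prop:key} is proved in Section \ref{sec-PP}.

\section{General Linear Groups and Descents of Characters}\label{sec-DC}

\subsection{Characters and their expansions}\label{ssec-germs}

Let $\Fo$ be the ring of integers of $F$, with maximal ideal $\Fp=\varpi\Fo$. Put $K_n=\GL_n(\Fo)$ and $K_n(r)=1+\mathrm M_n(\Fp^r)$. We write $\times$ for normalized parabolic induction and $\one_n$ for the trivial representation of $G_n$. The irreducible tempered representations are the products $\delta_1\times\cdots\times\delta_j$ of unitary discrete series. They are generic, and they determine their factors up to order.

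For $\lambda\vdash n$ put $I_\lambda=\one_{\lambda_1'}\times\one_{\lambda'_2}\times\cdots$. By \cite{Ho74}, the measures can be normalized so that $\widehat\mu_\lambda=\Theta_{I_\lambda}\circ\exp$ near $0$, and these germs are linearly independent. If $\pi$ is irreducible and tempered, then $c_{[n]}(\pi)=1$ by \cite{Ro75}.

Let $n=k+\ell$ and $t\in\Omega_k$. The centralizer of $t\oplus1_\ell$ is the product of a torus and $G_\ell$. By \cite[Theorem 16.2]{HC99}, there are unique constants $c_\lambda(\pi,t)$ such that
\begin{equation}\label{LCEt}
\Theta_\pi(t'\oplus g)=\sum_{\lambda\vdash\ell}c_\lambda(\pi,t)\,\Theta_{I_\lambda}(g)
\end{equation}
for $t'\in G_k$ near $t$ and regular $g\in G_\ell$ near $1$. These are the constants in \eqref{descent}.

Let $D$ be the Weyl discriminant and $\Phi_\pi=|D|^{1/2}\Theta_\pi$. For regular semisimple $g$, van Dijk's formula \cite{vD72} reads
\begin{equation}\label{vD}
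\Phi_{\pi_1\times\pi_2}(g)=\sum_{g=g_1\oplus g_2}\Phi_{\pi_1}(g_1)\Phi_{\pi_2}(g_2).
\end{equation}
The sum is over the $g$-stable decompositions of $F^n$ with summands of the appropriate dimensions. Hence unramified twists of the factors do not change $\Theta_{\pi_1\times\pi_2}$ on compact elements. On such elements, the alternating sum formula for the Steinberg character becomes
\begin{equation}\label{alt}
\sum_{i=0}^m(-1)^i\,\Theta_{\St_i\times\one_{m-i}}=0\qquad(m\geq1).
\end{equation}

\subsection{Descent and parabolic induction}\label{ssec-DPI}

Let $\CA_k$ be the space of class functions on $\Omega_k$, with $\CA_0=\BC$. We make $\CA=\prod_k\CA_k$ a commutative graded ring by
\[
|D(t)|^{1/2}(\alpha\beta)(t)=\sum_{t=t_1\oplus t_2}|D(t_1)D(t_2)|^{1/2}\alpha(t_1)\beta(t_2).
\]
The maps $\CD$ and $C$ extend linearly to virtual representations.

\begin{lem}\label{lem:ring}
\begin{enumerate}
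\item One has $\CD(\pi_1\times\pi_2)=\CD(\pi_1)\CD(\pi_2)$ and $C(\pi_1\times\pi_2)=C(\pi_1)C(\pi_2)$.
\item Let $\pi$ be a virtual representation of $G_n$. If $\CD(\pi)$ vanishes in degrees at most $k$, then so does $C(\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ tend to $1$ through regular diagonal elements of $G_\ell$. By \eqref{vD}, $\Phi_{I_\lambda}(x)$ tends to $\ell!$ if $\lambda=[\ell]$, and to $0$ otherwise. Also $|D(t\oplus x)|^{1/2}=|D(t)D(x)|^{1/2}\Delta(t)^\ell$ for $x$ near $1$. So \eqref{LCEt} gives
\begin{equation}\label{limit}
|D(t)|^{1/2}\Delta(t)\,\CD_k(\pi)(t)=\frac1{\ell!}\lim_{x\to1}\Phi_\pi(t\oplus x).
\end{equation}
Apply \eqref{vD} to $t\oplus x$. There are $\ell!/(\ell_1!\,\ell_2!)$ ways to split $x$ into parts of sizes $\ell_1$ and $\ell_2$, and $\Delta(t_1\oplus t_2)=\Delta(t_1)\Delta(t_2)$. This proves (1) for $\CD$. By \eqref{vD} again, the germ of $\Theta_{\pi_1\times\pi_2}$ at $1$ depends bilinearly on the germs of the factors. So it suffices to check (1) for $C$ on the $I_\lambda$, where it is clear.

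For (2), note that
\begin{equation}\label{trivial}
\CD(\one_m)=\Theta_{\one_{m-1}}+\Delta^{-1}\Theta_{\one_m},\qquad C(\one_m)=y_{m-1}\qquad(m\geq1).
\end{equation}
By (1), the lowest term of $\CD(I_\lambda)$ has degree $n-\lambda_1$ and equals $\Theta_{I_{\lambda^-}}$, where $\lambda^-=[\lambda_2,\lambda_3,\dots]$. Suppose that $C(\pi)\neq0$, and let $j$ be its lowest degree. For $t\in\Omega_j$ near $1$, formula \eqref{limit} shows that $\CD_j(\pi)(t)$ depends only on the germ of $\Theta_\pi$. Hence
\[
\CD_j(\pi)(t)=\sum_{\lambda_1=n-j}c_\lambda(\pi)\,\Theta_{I_{\lambda^-}}(t).
\]
This is not identically zero, by linear independence. Thus $j>k$.
\end{proof}

From \eqref{alt} and Lemma \ref{lem:ring} we get
\begin{equation}\label{Steinberg}
\sum_{n\geq0}(-z)^nC(\St_n)=\Big(1+\sum_{m\geq1}z^mC(\one_m)\Big)^{-1},
\end{equation}
and the same identity for $\CD$. The right-hand sides are given by \eqref{trivial}.

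\subsection{Descent and fixed vectors}\label{ssec-FV}

For integers $T\geq r\geq1$, consider the lattice
\[
\Fj=\begin{pmatrix}\Fp^r&\Fp^T\\ \Fp^T&\Fp^r\end{pmatrix}\subset \mathrm M_n(F),
\]
with diagonal blocks of sizes $n-1$ and $1$. It satisfies $\Fj\cdot\Fj\subset\varpi^r\Fj$. Thus $J_n(r,T)=1+\Fj$ is a compact open subgroup of $G_n$. It is normalized by $K_{n-1}$, and $J_n(r,r)=K_n(r)$. Compact groups will carry Haar measures of volume $1$.

\begin{lem}\label{lem:avg}
Let $t\in K_k$ and $c\geq0$ be such that $\varpi^c(1-t)^{-1}$ exists and is integral. Let $T\geq r>2c$ and $\ell\geq1$. For any representation $\pi$ of $G_{k+\ell}$ of finite length,
\[
\tr\big(t\oplus1_\ell\mid\pi^{J_{k+\ell}(r,T)}\big)=\int_{K_k(r)}\int_{J_\ell(r,T)}\Theta_\pi(xt\oplus g)\,dg\,dx .
\]
\end{lem}

\begin{proof}
Put $s=t\oplus1_\ell$, and write $\Fj=\Fj_0\oplus\Fj_1$ for the diagonal and off-diagonal parts with respect to $F^k\oplus F^\ell$. Let $Y\in\Fj_0$ and $Z\in\Fj_1$. There is a unique off-diagonal $X$ with $X-sXs^{-1}=Z$, and it lies in $\varpi^{-c}\Fj$. Then
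\[
(1+X)(1+Y)s(1+X)^{-1}=\big(1+Y+Z+\mathcal E(Y+Z)\big)s,
\]
where $\mathcal E$ is a signed sum of products of $m\geq2$ factors among $X$, $Y$ and $sXs^{-1}$. Any product of $m\geq 2$ elements of $\varpi^{-c}\Fj$ lies in $\varpi^{(m-1)r-mc}\Fj\subset\varpi^{m-1}\Fj$. So $\mathcal E$ is a contraction for the norm with unit ball $\Fj$. Hence $\mathrm{id}+\mathcal E$ is an isometric bijection of $\Fj$, and it preserves the Haar measure. The trace in question is the average of the locally integrable class function $\Theta_\pi$ over $(1+\Fj)s$. By this change of variables, it equals the average over $(1+\Fj_0)s$.
\end{proof}

For fixed $r$, put $\Sigma_m=\bigoplus\chi_1\times\cdots\times\chi_m$, where each $\chi_i$ runs over the characters of $F^\times/\varpi^{\BZ}(1+\Fp^r)$. Let $b_m=\dim\Sigma_m^{K_m(r)}>0$, with $b_0=1$.

\begin{prop}\label{prop:key}
Fix $r\geq1$. Let $\pi,\pi'$ be irreducible tempered representations of $G_{n+1}$ whose central characters are trivial on $1+\Fp^r$, and put $J=J_{n+1}(r,T)$. As $T\to\infty$, the following hold.
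\begin{enumerate}
\item $n!\,(2T)^{-n}\dim\pi^J$ tends to $b_n$.
\item Let $1\leq k\leq n$, and assume that $m_\delta=0$ whenever $d_\delta<k$. Then for $\kappa\in K_n$,
\[
\frac{(n-k)!}{(2T)^{n-k}}\Big(\tr(\kappa\mid\pi^J)-\tr(\kappa\mid\pi'^J)\Big)
\longrightarrow\sum_{\delta\in\DS_k}m_\delta\,\tr\big(\kappa\mid(\delta\times\Sigma_{n-k})^{K_n(r)}\big).
\]
\end{enumerate}
\end{prop}

The proof occupies Section \ref{sec-PP}.

\section{Arithmetic Data}\label{sec-AD}

\subsection{Conductors of pairs}

We use the local Langlands correspondence for $G_n$, which preserves the local factors of pairs (\cite{HT01,He00}). The parameter of a discrete series $\delta$ has the form $\rho\boxtimes S_j$. Here $\rho$ is an irreducible representation of the Weil group, and $S_j$ is the $j$-dimensional irreducible representation of $\mathrm{SL}_2(\BC)$. Let $\delta^\pm$ be the discrete series with parameter $\rho\boxtimes S_{j\pm1}$. If $j=1$, then $\delta^-$ is the trivial representation of $G_0$.

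\begin{lem}\label{lem:cond}
Let $e\geq0$.
\begin{enumerate}
\item Each $\DS_k$ has only finitely many classes of slope at most $e$.
\item If a tempered representation $\pi$ of $G_n$ has slope at most $e$, and $\delta$ has slope $e'>e$, then $a(\pi,\delta)=n\,d_\delta(1+e')$.
\item On the classes of slope at most $e$, the matrix
\[
B(\delta,\delta')=(1+e)d_\delta d_{\delta'}-a(\delta,\delta')
\]
is symmetric and positive definite.
\item The number $a(\delta^+,\delta')+a(\delta^-,\delta')-2a(\delta,\delta')$ equals $f_\delta$ if $\delta'$ is in the class of $\delta$, and is $0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
A discrete series of $G_k$ of bounded slope has bounded conductor. By \cite{JPSS81}, it has non-zero vectors fixed by a subgroup $K_k(r)$ that depends only on the bound. Part (1) follows from Harish-Chandra's finiteness theorem \cite[VIII.1]{W03}.

Let $I_F$ be the inertia group, with upper ramification subgroups $I_F^v$. A Weil--Deligne representation $(V,N)$ has conductor
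\[
a(V)=\dim V-\dim(\ker N)^{I_F}+\int_0^\infty\big(\dim V-\dim V^{I_F^v}\big)\,dv .
\]
In (2), the group $I_F^v$ has no invariants on $\varphi_\pi\otimes\varphi_\delta^\vee$ for $v<e'$, and acts trivially for $v>e'$. This gives (2).

If $\varphi_\delta=\rho\boxtimes S_j$ and $\varphi_{\delta'}=\rho'\boxtimes S_l$ have slopes at most $e$, we get
\[
B(\delta,\delta')=\min(j,l)\dim\Hom_{I_F}(\rho',\rho)+jl\int_0^e\dim\Hom_{I_F^v}(\rho',\rho)\,dv .
\]
By Clifford theory, $\dim\Hom_{I_F}(\rho',\rho)$ is $f_\delta$ if $\rho'$ is an unramified twist of $\rho$, and is $0$ otherwise. Since the matrix $(\min(j,l))$ is positive definite, so is the first term. The second term is positive semidefinite, which proves (3). Taking second differences in $j$, with $e$ large, gives (4).
\end{proof}

By (1) and (2), only finitely many $m_\delta(\pi,\pi')$ are non-zero in each rank.

\subsection{Conductors as winding numbers}\label{ssec-wind}

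The twists $\delta_\theta=\delta|\det|^{i\theta}$ of a unitary discrete series form a circle, with $\theta$ taken modulo $2\pi/(f_\delta\log q)$. A {\sl multiplier} is a function $u$ of absolute value $1$ on the set of all unitary discrete series, smooth on each of these circles. We extend it to tempered representations by
\[
u(\delta_1\times\cdots\times\delta_j)=u(\delta_1)\cdots u(\delta_j).
\]
Let $w(u,\delta)\in\BZ$ be its winding number on the circle of $\delta$, oriented by increasing $\theta$.

Fix a character $\psi$ of $F$ that is trivial on $\Fo$ and non-trivial on $\Fp^{-1}$. Let $\pi$ be an irreducible tempered representation of $G_{n+1}$. For tempered $\sigma$ with central character $\omega_\sigma$, put
\[
\gamma_\pi(\sigma)=\omega_\sigma(-1)^n\,\gamma(\tfrac12,\pi\times\sigma^\vee,\psi).
\]

\begin{lem}\label{lem:wind}
The function $\gamma_\pi$ is a multiplier, and $w(\gamma_\pi,\delta)=a(\pi,\delta)/f_\delta$.
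\end{lem}

\begin{proof}
Gamma factors are multiplicative, and
\[
\gamma(\tfrac12,\pi\times\delta_\theta^\vee,\psi)=\varepsilon(\tfrac12,\pi\times\delta^\vee,\psi)\,q^{i\theta a(\pi,\delta)}\,
\frac{L(\frac12+i\theta,\pi^\vee\times\delta)}{L(\frac12-i\theta,\pi\times\delta^\vee)} .
\]
The root number has absolute value $1$, and the two $L$-values are complex conjugates. Each $L(s)^{-1}$ is a polynomial in $q^{-s}$ with constant term $1$ and with no zero for $\mathrm{Re}\,s>0$. So the $L$-factors are smooth in $\theta$ and do not wind.
\end{proof}

In particular the numbers \eqref{mdelta} are integers.

\section{Characters and Arithmetic First Descent}\label{sec-SAFD}

\subsection{Proof of Theorem \ref{thm:SA}}

Let $k\geq1$, and assume that $m_\delta=0$ for $d_\delta<k$. We prove \eqref{law} under this hypothesis alone.

Suppose first that $k<n$, and put $\ell=n-k$. Let $t\in\Omega_k$. After conjugation we may assume that $t\in K_k$. Choose $r$ so large that the following hold.
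\begin{itemize}
\item Lemma \ref{lem:avg} applies to $t$, and Proposition \ref{prop:key} applies to $\pi,\pi'$.
\item The expansions \eqref{LCEt} of $\pi$ and $\pi'$ are valid on $K_k(r)t\times K_\ell(r)$.
\item Each $\Theta_\delta$ with $\delta\in\DS_k$ and $m_\delta\neq0$ is constant on $K_k(r)t$.
\end{itemize}
Put $J=J_n(r,T)$. By Lemma \ref{lem:avg},
\begin{equation}\label{step1}
\tr(t\oplus1_\ell\mid\pi^J)=\sum_{\lambda\vdash\ell}c_\lambda(\pi,t)\dim I_\lambda^{J_\ell(r,T)},
\end{equation}
and likewise for $\pi'$. By \eqref{alt}, the character of $I_\lambda$ agrees on compact elements with an integral combination of irreducible tempered characters having unramified central character. The sum of the coefficients is $c_{[\ell]}(I_\lambda)$, which is $1$ for $\lambda=[\ell]$ and $0$ otherwise. Proposition \ref{prop:key}(1) for $G_\ell$ and \eqref{step1} now give
\begin{equation}\label{step2}
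\lim_{T\to\infty}\frac{(\ell-1)!}{(2T)^{\ell-1}}\,\tr(t\oplus1_\ell\mid\pi^J)=b_{\ell-1}\,c_{[\ell]}(\pi,t).
\end{equation}

Next we claim that, for $\delta\in\DS_k$ with $m_\delta\ne0$,
\begin{equation}\label{step3}
\tr\big(t\oplus1_{\ell-1}\mid(\delta\times\Sigma_{\ell-1})^{K_{n-1}(r)}\big)=b_{\ell-1}\,\Delta(t)^{1-\ell}\,\Theta_\delta(t).
\end{equation}
This is clear if $\ell=1$, so let $\ell\geq2$. By \eqref{vD} and summation over the $\chi_i$, the character of $\Sigma_{\ell-1}$ vanishes at a regular compact element unless all its eigenvalues lie in $1+\Fp^r$. With $c$ as in Lemma \ref{lem:avg}, the eigenvalues $\zeta$ of any $t'\in K_k(r)t$ satisfy $|\zeta-1|\geq q^{-c}>q^{-r}$. So for $g\in K_{\ell-1}(r)$ only one term of \eqref{vD} survives, and
\[
\Theta_{\delta\times\Sigma_{\ell-1}}(t'\oplus g)=\Delta(t)^{1-\ell}\,\Theta_\delta(t)\,\Theta_{\Sigma_{\ell-1}}(g).
\]
Lemma \ref{lem:avg} with $T=r$ gives \eqref{step3}.

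Insert \eqref{step2} and \eqref{step3} into Proposition \ref{prop:key}(2) for $G_n$, with $\kappa=t\oplus1_{\ell-1}$. We obtain
\[
c_{[\ell]}(\pi,t)-c_{[\ell]}(\pi',t)=\Delta(t)^{1-\ell}\sum_{\delta\in\DS_k}m_\delta\,\Theta_\delta(t),
\]
which is \eqref{law}. The hypothesis also holds with any smaller positive integer in place of $k$, and $\CD_0(\pi)=\CD_0(\pi')=1$. Hence $\CD(\pi)-\CD(\pi')$ vanishes in degrees less than $k$.

If $k\geq n$, multiply both $\pi$ and $\pi'$ by $k$ copies of $\one_1$. This does not change the $m_\delta$. It multiplies $\CD(\pi)-\CD(\pi')$ by an element with constant term $1$. So the same conclusions hold.

It remains to see that the $\Theta_\delta$, $\delta\in\DS_k$, are linearly independent on $\Omega_k$. Choose representatives on which the scalar $\varpi$ acts trivially, and suppose that a finite sum $\sum x_\delta\Theta_\delta$ vanishes on $\Omega_k$. Let $\eta$ run over the unramified characters with $\eta^k=1$. Since elliptic elements with unit determinant are compact, $\sum_{\delta,\eta}x_\delta\Theta_{\delta\otimes\eta}$ vanishes on all regular elliptic elements. By the orthogonality relations, all $x_\delta$ are zero. Therefore $\fs(\pi,\pi')=\fa(\pi,\pi')$. \qed

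\subsection{Relations among conductors and among characters}

\begin{cor}\label{cor:rel}
Let $\pi_i$ be finitely many irreducible tempered representations of groups $G_{n_i}$, and let $x_i\in\BQ$. Assume that $\sum x_in_i=0$, and that $\sum x_i\,a(\pi_i,\delta)=0$ whenever $d_\delta\leq k$. Then
\[
\prod_i\CD(\pi_i)^{x_i}=1\qquad\text{and}\qquad\prod_iC(\pi_i)^{x_i}=1
\]
in degrees at most $k$.
\end{cor}

\begin{proof}
Roots with constant term $1$ are unique, so we may assume that $x_i\in\BZ$. Let $\Pi$ be the product of the $\pi_i$ with $x_i>0$, each repeated $x_i$ times. Define $\Pi'$ in the same way from the negative $x_i$. These are irreducible tempered representations of the same group, and $\fa(\Pi,\Pi')>k$. By Theorem \ref{thm:SA}, $\CD(\Pi)=\CD(\Pi')$ in degrees at most $k$. Now apply Lemma \ref{lem:ring}.
\end{proof}

This extends the law \eqref{law} beyond the first occurrence.

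\begin{cor}\label{cor:euler}
For irreducible tempered representations $\pi,\pi'$ of $G_n$,
\[
\CD(\pi)=\CD(\pi')\prod_{k\geq1}\ \prod_{\delta\in\DS_k}\Big(\frac{\CD(\delta)^2}{\CD(\delta^+)\CD(\delta^-)}\Big)^{m_\delta(\pi,\pi')},
\]
and the same holds for $C$. The products are finite in each degree.
\end{cor}

\begin{proof}
By Lemma \ref{lem:cond}(4) and Corollary \ref{cor:rel}, the factor for $\delta$ equals $1$ in degrees less than $d_\delta$. By the same lemma, for each $k$ the formal sum
\[
\pi-\pi'-\sum_{d_\delta\leq k}m_\delta(2\delta-\delta^+-\delta^-)
\]
satisfies the hypotheses of Corollary \ref{cor:rel}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:CF} and Corollary \ref{cor:all}}

The system \eqref{system} has as many equations as unknowns. Let $x$ be a rational solution of the homogeneous system. By Lemma \ref{lem:cond}(2) and the equation $\sum x(\delta)d_\delta=0$, we have $\sum x(\delta)a(\delta,\delta')=0$ for every $\delta'$ of rank less than $n$, whatever its slope. By Corollary \ref{cor:rel}, the series $\sum x(\delta)\log C(\delta)$ vanishes in degrees less than $n$.

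The variable $y_{n-1}$ does not occur in $C(\delta)$ for $\delta\in S$. By \eqref{Steinberg}, it has coefficient $(-1)^{n-1}$ in $C(\St_n)$, and hence in $\log C(\St_n)$. So $x(\St_n)=0$. Then $B(x,x)=0$, and $x=0$ by Lemma \ref{lem:cond}(3). Thus \eqref{system} has a unique solution $\omega$.

By Lemma \ref{lem:cond}(2) again, the formal sum $\pi-\sum\omega(\delta)\delta$ satisfies the hypotheses of Corollary \ref{cor:rel} with $k=n-1$. This proves \eqref{product}, and Theorem \ref{thm:CF}.

We turn to Corollary \ref{cor:all}. On compact elements, a standard module has the same character as the tempered representation obtained by removing its real exponents. So we may assume that $\pi$ is tempered. For $n=1$ we have $C(\pi)=1$. For $n\geq2$ the polynomial $C(\pi)$ has degree less than $n$, so \eqref{product} and \eqref{Steinberg} compute it by induction.

The product in $\CA$, evaluated at a diagonal element, involves only diagonal elements. So \eqref{product} computes $\CD_k(\pi)$ on diagonal elements for $k<n$, given the same functions for smaller groups. The induction is completed in degree $n$ by
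\[
\Theta_\pi(\mathrm{diag}(t_1,\dots,t_n))=\omega_\pi(t_n)\,\CD_{n-1}(\pi)(\mathrm{diag}(t_1/t_n,\dots,t_{n-1}/t_n)),
\]
where the central character $\omega_\pi$ corresponds to $\det\varphi_\pi$. \qed

\subsection{Examples}

Let $\pi$ be irreducible and tempered, with $n\geq2$. Compare the coefficients of $y_{n-1}$ in \eqref{product}, and those of $y_1$ in Corollary \ref{cor:euler} with $\pi'=I_{[n]}$. Since $C(\St_2)=1-y_1$, we find
\[
c_{[1^n]}(\pi)=(-1)^{n-1}\omega(\St_n),\qquad
c_{[n-1,1]}(\pi)=\sum_{\chi\in\widehat{\Fo^\times}}\big(n\,a(\chi)-a(\pi\otimes\chi)\big).
\]

Now let $\varphi_\pi$ be irreducible on the Weil group, with Swan conductor $1$. We allow $p$ to divide $n$. For $e=1/n$, the set $S$ consists of classes of slope zero, and $a(\pi,\delta)=(n+1)d_\delta$ on $S$. Let $\tau$ run over the supercuspidal classes in $S$, and let $\delta_\tau$ have parameter $\varphi_\tau\boxtimes S_j$ with $j=\lfloor(n-1)/d_\tau\rfloor$. We have $f_\tau=d_\tau$, and $\sum_{d_\tau\mid m}d_\tau=q^m-1$ for $1\leq m<n$. It follows that
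\[
\omega=\frac{q^n-1}{q-1}\,(\St_n-\St_{n-1})-\sum_\tau\delta_\tau
\]
solves \eqref{system}. For $n=3$, Theorem \ref{thm:CF} gives
\[
C(\pi)=1-(q+2)\,y_1+(q^2+q+1)\,y_2 .
\]

\section{Proof of Proposition \ref{prop:key}}\label{sec-PP}

The case $n=0$ is trivial. We fix $n,r\geq1$ and put $G=G_n$ and $K=K_n(r)$. Let $U\subset G$ be the upper triangular unipotent subgroup, and let $\delta_B$ be the modulus character of the Borel subgroup.

\subsection{Multipliers on Whittaker spaces}

For $\Gamma\subset\{1,\dots,n-1\}$ put
\[
\psi_\Gamma(\nu)=\psi\Big(\sum_{i\notin\Gamma}\nu_{i,i+1}\Big)\quad(\nu\in U),\qquad \CH_\Gamma=L^2(U\backslash G,\psi_\Gamma)^K .
\]
We omit $\Gamma$ when it is empty. Cutting at $\Gamma$ defines a standard Levi subgroup, and $L^2(U\backslash G,\psi_\Gamma)$ is unitarily induced from the tensor product of the Whittaker spaces of its blocks. We use two forms of the Plancherel theorem.

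\begin{itemize}
\item[(P1)] The space $L^2(U\backslash G,\psi)$ is the direct integral of the irreducible tempered representations $\sigma$, each with multiplicity one, against the Plancherel measure. The $\sigma$-component of a Harish-Chandra Schwartz function is given by its inner products with the functions in the Whittaker model $\CW(\sigma,\psi)$ (\cite{De13}, \cite[\S6.3]{SV17}).
\item[(P2)] Let $u$ be a function on the tempered dual of $G$ that is smooth on each family $\delta_{1,\theta_1}\times\cdots\times\delta_{j,\theta_j}$. There is a unique $K$-bi-invariant Harish-Chandra Schwartz function $\xi_u$ that acts on each $\sigma^K$ by $u(\sigma)$. It depends continuously on $u$ (\cite[VII.2 and VIII.1]{W03}).
\end{itemize}
We write $u_\Gamma$ for the action of $\xi_u$ on $\CH_\Gamma$. If $u$ is a multiplier, then $u_\Gamma$ is unitary. In that case multiplicativity and (P1) for the blocks show that
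\begin{equation}\label{factor}
u_\Gamma\text{ is induced from }u\otimes\cdots\otimes u .
\end{equation}

For $x\in\BZ^n$ put $a_x=\mathrm{diag}(\varpi^{x_1},\dots,\varpi^{x_n})$, and let $E=L^2(K_n/K)$. The map
\[
\phi\longmapsto\big(\delta_B(a_x)^{-1/2}\phi(a_x\,\cdot\,)\big)_{x\in\BZ^n}
\]
identifies $\CH_\Gamma$ with a subspace $\bigoplus_xE_{\Gamma,x}$ of $\ell^2(\BZ^n;E)$. Here $E_{\Gamma,x}$ consists of the functions that transform on the left under $U\cap K_n$ by $\nu\mapsto\psi_\Gamma(a_x\nu a_x^{-1})$. For $\Gamma=\emptyset$ this gives
\begin{equation}\label{dominant}
E_x=0\quad\text{unless}\quad x_i-x_{i+1}\geq-r\ \text{ for all }i,
\end{equation}
and $\dim E_x=b_n$ if $x_1\geq\cdots\geq x_n$. We extend operators on $\CH_\Gamma$ by zero, and write them as matrices with entries $A(x,y)\in\mathrm{End}(E)$.

Let $P$ and $Q$ be multiplication by the characteristic functions of
\[
\{x_n\geq-T\}\qquad\text{and}\qquad\{x_1\leq T\}.
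\]
A {\sl word} $A$ is a finite product of operators $u$ as in (P2) and of $P$, $1-P$, $Q$, $1-Q$. It defines an operator $A_\Gamma$ on each $\CH_\Gamma$, which commutes with $K_n$.

We say that a quantity {\sl decays in} $\Lambda\geq0$ if it is $O((1+\Lambda)^{-N})$ for every $N$, uniformly in $x$, $y$ and $T$. If it decays in $\Lambda$ and in $\Lambda'$, then it decays in $\Lambda+\Lambda'$. Put $z_+=\max(z,0)$ and $\gap_\Gamma(x)=\min_{i\in\Gamma}(x_i-x_{i+1})_+$.

\begin{lem}[Locality]\label{lem:loc}
Let $A$ be a word.
\begin{enumerate}
\item $A_\Gamma(x,y)$ decays in $|x-y|$.
\item For $\Gamma\neq\emptyset$, the difference $A(x,y)-A_\Gamma(x,y)$ decays in $\gap_\Gamma(x)$.
\item If $A$ contains $P$, $1-P$ or $Q$, then $A(x,y)$ decays in $(-T-x_n)_+$, $(x_n+T)_+$ or $(x_1-T)_+$, respectively.
\end{enumerate}
The implied constants are controlled by Schwartz seminorms of the functions $\xi_u$ in $A$.
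\end{lem}

\begin{proof}
By the Iwasawa decomposition, $u_\Gamma(x,y)$ is the integral operator on $E$ with kernel
\[
(\kappa,\kappa')\longmapsto\delta_B(a_{y-x})^{-1/2}\int_U\xi_u(\kappa^{-1}\nu a_{y-x}\kappa')\,\psi_\Gamma(a_x\nu a_x^{-1})\,d\nu .
\]
Let $\Xi$ be Harish-Chandra's function. By \cite[II.4.5]{W03}, for each $N$ there is $N'$ such that
\[
\delta_B(a_z)^{-1/2}\int_U\Xi(\nu a_z)(1+\log\|\nu a_z\|)^{-N'}d\nu\ll(1+|z|)^{-N}.
\]
This proves (1) for $A=u$. The integrands for $u$ and $u_\Gamma$ agree unless $|\nu_{i,i+1}|>q^{x_i-x_{i+1}}$ for some $i\in\Gamma$. On that set $\log\|\nu a_{y-x}\|\gg\gap_\Gamma(x)$. Since $\xi_u$ is a Schwartz function, we get (2) for $A=u$.

The cutoffs are diagonal and are given by the same formulas for all $\Gamma$. Properties (1) and (2) pass to products, because
\[
AA'-A_\Gamma A'_\Gamma=(A-A_\Gamma)A'+A_\Gamma(A'-A'_\Gamma)
\]
and $\gap_\Gamma$ is Lipschitz. Finally, (3) follows from (1) by expanding the matrix product, since an intermediate index must lie in the support of the cutoff.
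\end{proof}

By \eqref{dominant} and Lemma \ref{lem:loc}, a word containing both $P$ and $Q$ has an absolutely summable matrix on $\CH$. So it is of trace class, and its factors may be permuted cyclically under the trace. For a multiplier $u$ and $\kappa\in K_n$, put
\[
\mathcal I_T(u,\kappa)=\tr\big(\kappa\,P\,u^{-1}Q\,u\mid\CH\big).
\]

\subsection{The Kirillov model}

\begin{lem}\label{lem:kir}
With $\pi$ and $J$ as in Proposition \ref{prop:key}, one has $\tr(\kappa\mid\pi^J)=\mathcal I_T(\gamma_\pi,\kappa)$.
\end{lem}

\begin{proof}
For $W\in\CW(\pi,\psi)$ and $g\in G$, put
\[
RW(g)=W\begin{pmatrix}g&0\\0&1\end{pmatrix},\qquad R'W(g)=W\begin{pmatrix}0&1\\g&0\end{pmatrix}.
\]
Both maps are $G$-equivariant. The map $R$ is injective, and its image contains the smooth $(U,\psi)$-equivariant functions with compact support modulo $U$ (\cite{GK75,BZ77}).

The function $RW$ is supported where all $x_i$ are bounded below. Since $\pi$ is tempered, it is bounded there by $\delta_B(a_x)^{1/2}|\det a_x|^{1/2}$ times a power of $1+|x|$. Similarly $R'W$ is supported where all $x_i$ are bounded above, with $|\det a_x|^{-1/2}$ in the bound. So both are Harish-Chandra Schwartz functions.

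Let $\sigma$ be tempered and $W_\sigma\in\CW(\sigma,\psi)$. Apply the functional equation of \cite[Theorem 2.7]{JPSS83} to $W$ and $\overline{W_\sigma}$ at $s=\frac12$. On its dual side substitute $g\mapsto w_n{}^tg^{-1}$, where $w_n$ is the antidiagonal permutation matrix. The result is
\[
\langle R'W,W_\sigma\rangle=\gamma_\pi(\sigma)\,\langle RW,W_\sigma\rangle .
\]
By (P1), $R'=\gamma_\pi R$ on $K$-fixed vectors.

Let $e_1,\dots,e_n$ be the standard column vectors. Under $R$, the element $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts as multiplication by $\psi({}^te_n\,g\,b)$. Its average over $b\in(\Fp^T)^n$ is $P$. Under $R'$, the element $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ acts as multiplication by $\psi(c\,g^{-1}e_1)$. Its average over $c\in(\Fp^T)^n$ is $Q$.

The block diagonal part of $J$ acts trivially on $\pi^K$, by the hypothesis on the central character. By the Iwahori decomposition of $J$, the projector $\pi(e_J)$ therefore satisfies
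\[
R\,\pi(e_J)=P\gamma_\pi^{-1}Q\gamma_\pi R\qquad\text{on }\pi^K .
\]
Now $R(\pi^K)$ is dense in $\CH$, and $\pi^J$ is finite-dimensional. So $P\gamma_\pi^{-1}Q\gamma_\pi$ is an idempotent with image $R(\pi^J)$.
\end{proof}

\subsection{Invariance under deformation}

The next lemma is the main place where multiplicativity is used.

\begin{lem}\label{lem:hom}
Let $u,u'$ be multipliers with the same winding numbers. Then $\mathcal I_T(u',\kappa)-\mathcal I_T(u,\kappa)$ decays in $T$.
\end{lem}

\begin{proof}
Write $u'=ue^{ih}$, with $h$ real and smooth on each circle. Extend $h$ additively to tempered representations. For $0\leq\tau\leq1$, let $u_\tau=ue^{i\tau h}$, which is a multiplier, and put $P_\tau=u_\tau Pu_\tau^{-1}$. By (P2) and Lemma \ref{lem:loc}, we may differentiate under the trace, and all estimates are uniform in $\tau$. We get
\[
\frac d{d\tau}\mathcal I_T(u_\tau,\kappa)=i\,\tr(\kappa P_\tau[Q,h])=i\,\tr(\kappa[P_\tau,Q]h).
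\]
Since $h$ is bounded on $\CH$, it suffices to show that $\sum_{x,y}\|[P_\tau,Q](x,y)\|$ decays in $T$.

We have $[P_\tau,Q](x,y)=(Q(y)-Q(x))P_\tau(x,y)$. If this is non-zero, then $x_1\neq y_1$ and $|x_1-T|\leq|x-y|$. So it decays in $|x-y|+|x_1-T|$.

Since $x\neq y$, the entry $P_\tau(x,y)$ is also the entry of $-u_\tau(1-P)u_\tau^{-1}$. So it decays in $(x_n+T)_+$.

Let $\Gamma=\{i\}$. The cutoff $P$ involves only the second block. By \eqref{factor}, the operator $(P_\tau)_\Gamma$ is induced from $1\otimes u_\tau Pu_\tau^{-1}$. It commutes with functions of $x_1$, so its entry at $(x,y)$ is zero. By Lemma \ref{lem:loc}(2) and \eqref{dominant}, $P_\tau(x,y)$ decays in $|x_i-x_{i+1}|$.

Altogether, $[P_\tau,Q](x,y)$ decays in
\[
|x-y|+\sum_{i=1}^n|x_i-T|+(x_n+T)_+ .
\]
This quantity is at least $2T$. Summing over $x$ and $y$ proves the lemma.
\end{proof}

\subsection{The contribution of discrete series}

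Fix $1\leq k\leq n$. Let $v$ be a multiplier equal to $1$ on the discrete series of rank less than $k$, and put
\[
X=v^{-1}Qv-Q=v^{-1}[Q,v],\qquad \rho(x)=\sum_{i=1}^k|x_i-T| .
\]
An entry $[Q,v](x,y)$ can be non-zero only if $x_1\neq y_1$ and $|x_1-T|\leq|x-y|$. For $i<k$, the operator $v_{\{i\}}$ is induced from $1\otimes v$, so it has no non-zero entry with $x_1\neq y_1$. As in the preceding proof, $[Q,v](x,y)$ decays in $|x-y|+\rho(x)$. By Lemma \ref{lem:loc}(1), for every word $A$,
\begin{equation}\label{wall}
(AX)(x,y)\text{ decays in }|x-y|+\rho(x).
\end{equation}

\begin{lem}\label{lem:disc}
If $k=n$, then $X$ is of trace class, and
\[
\tr(\kappa X)=-\sum_{\delta\in\DS_n}w(v,\delta)\,\tr(\kappa\mid\delta^K).
\]
\end{lem}

\begin{proof}
The first assertion follows from \eqref{wall}. Let $Q'$ be the cutoff to the set $\{x_1+\cdots+x_n\leq nT\}$. On the support of $Q-Q'$ we have $|x_1-T|\leq\sum_i|x_i-x_{i+1}|$. Also $(v-1)_{\{i\}}=0$ for every $i$, so $(v-1)(x,y)$ decays in $|x-y|+\sum_i|x_i-x_{i+1}|$. Hence $(Q-Q')(v-1)$ and $(v-1)(Q-Q')$ are of trace class. As $v-1$ commutes with $\kappa v^{-1}$, cyclicity gives $\tr(\kappa v^{-1}[Q-Q',v])=0$. So we may replace $Q$ by $Q'$.

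We have $v(\sigma)=1$ unless $\sigma$ is a discrete series. By (P1), the circle of $\delta\in\DS_n$ contributes to $\CH$ a summand $\CH_\delta$, isomorphic to the space of $L^2$-functions on that circle with values in $\delta^K$. Only finitely many $\CH_\delta$ are non-zero.

Multiplication by $|\det|^{-i\tau}$ preserves $\CH_\delta$. So $\CH_\delta=\bigoplus_j\CH_{\delta,j}$ is graded by $j=x_1+\cdots+x_n$, and is stable under $Q'$. If $\phi$ has degree $j$ and $W\in\CW(\delta,\psi)$, then
\[
\langle\phi,W|\det|^{i\theta}\rangle=q^{ij\theta}\langle\phi,W\rangle .
\]
Thus the coordinate $z=q^{if_\delta\theta}$ of the circle acts as a unitary operator that raises the degree by $f_\delta$. Let $M$ be the sum of the $\CH_{\delta,j}$ with $nT-f_\delta<j\leq nT$. Then $\CH_\delta=\bigoplus_{m\in\BZ}z^mM$, and $Q'$ is the projection onto the terms with $m\leq0$. Comparing the spectral multiplicities of $z$ on each isotypic component shows that $M\cong\delta^K$ as a representation of $K_n$.

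Write $v=\sum_m\widehat v(m)z^m$ on this circle. On $\ell^2(\BZ)$, a direct computation gives
\[
\tr(v^{-1}[Q',v])=-\sum_mm\,|\widehat v(m)|^2=-\frac1{2\pi i}\oint v^{-1}dv=-w(v,\delta).
\]
Tensor with $M$ and sum over $\delta$.
\end{proof}

\begin{lem}\label{lem:asymp}
For any $1\leq k\leq n$ and any multiplier $u$,
\begin{multline*}
\lim_{T\to\infty}\frac{(n-k)!}{(2T)^{n-k}}\big(\mathcal I_T(u,\kappa)-\mathcal I_T(uv,\kappa)\big)\\
=\sum_{\delta\in\DS_k}w(v,\delta)\,\tr\big(\kappa\mid(\delta\times\Sigma_{n-k})^K\big).
\end{multline*}
\end{lem}

\begin{proof}
Put $Y=uPu^{-1}X$. Then
\begin{equation}\label{diagsum}
\mathcal I_T(uv,\kappa)-\mathcal I_T(u,\kappa)=\sum_x\tr(\kappa Y(x,x)).
\end{equation}
By \eqref{wall} and Lemma \ref{lem:loc}(3), $Y(x,x)$ decays in $\rho(x)+(-T-x_n)_+$.

Write $x'=(x_1-T,\dots,x_k-T)$ and $x''=(x_{k+1},\dots,x_n)$. For given $x'$ and $j\ge0$, the number of $x''$ allowed by \eqref{dominant} with $x_n\geq-T-j$ is $O((T+|x'|+j)^{n-k})$. Hence
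\[
T^{k-n}\sum_{x''}\|Y(x,x)\|\quad\text{decays in }|x'| .
\]
By dominated convergence, we may compute the limit for each $x'$ separately.

Fix $x'$, and let $\Gamma=\{k,\dots,n-1\}$. Call $x''$ {\sl separated} if $x_i-x_{i+1}\geq\sqrt T$ for all $i\in\Gamma$ and $x_n+T\geq\sqrt T$. The number of separated $x''$ is asymptotic to $(2T)^{n-k}/(n-k)!$. The terms with $x_n<-T-\sqrt T$ have a sum that tends to zero. The remaining non-separated terms are bounded, and their number is $o(T^{n-k})$.

For separated $x''$, write $Y=X-u(1-P)u^{-1}X$. By Lemma \ref{lem:loc}(2) and (3), the difference $Y(x,x)-X_\Gamma(x,x)$ tends to zero uniformly. By \eqref{factor}, $X_\Gamma$ is induced from $X^{(k)}\otimes1\otimes\cdots\otimes1$, where $X^{(k)}$ is the operator $X$ for $G_k$. Since $v$ commutes with the center of $G_k$, the entry $X_\Gamma(x,x)$ depends only on $x'$. So \eqref{diagsum}, multiplied by $(n-k)!/(2T)^{n-k}$, tends to
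\[
\sum_{x'\in\BZ^k}\tr(\kappa X_\Gamma(x,x)).
\]

This is the trace of $\kappa X_\Gamma$ on the part of $\CH_\Gamma$ with a fixed $x''$. As a representation of $\GL_n(\Fo/\Fp^r)$, that part is parabolically induced from the tensor product of the space $\CH$ for $G_k$ and $n-k$ copies of the regular representation of $(\Fo/\Fp^r)^\times$. Lemma \ref{lem:disc} for $G_k$ and the formula for induced characters complete the proof.
\end{proof}

\subsection{End of the proof}

By \eqref{dominant}, and since $\dim E_x=b_n$ for dominant $x$,
\[
\mathcal I_T(1,1)=\sum_{x_1\leq T,\ x_n\geq-T}\dim E_x\sim\frac{(2T)^n}{n!}\,b_n .
\]
Lemma \ref{lem:asymp} with $k=1$, $u=1$ and $v=\gamma_\pi$ shows that $\mathcal I_T(\gamma_\pi,1)$ differs from this by $O(T^{n-1})$. Part (1) of Proposition \ref{prop:key} follows from Lemma \ref{lem:kir}.

For Part (2), let $v$ be the multiplier equal to $1$ on the discrete series of rank less than $k$, and to $\gamma_{\pi'}/\gamma_\pi$ on the others. By Lemma \ref{lem:wind} and the hypothesis, $w(v,\delta)=m_\delta$ for all $\delta$. So $\gamma_\pi v$ and $\gamma_{\pi'}$ have the same winding numbers. Lemmas \ref{lem:kir} and \ref{lem:hom} give
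\[
\tr(\kappa\mid\pi^J)-\tr(\kappa\mid\pi'^J)=\mathcal I_T(\gamma_\pi,\kappa)-\mathcal I_T(\gamma_\pi v,\kappa)+o(1).
\]
Now apply Lemma \ref{lem:asymp} with $u=\gamma_\pi$. \qed

\end{document}
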